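\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,mathtools}
\usepackage[left=2.9cm,right=2.9cm,top=2.66cm,bottom=2.66cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calR}{\mathcal{R}}
\newcommand{\calT}{\mathcal{T}}
\newcommand{\rmS}{\mathrm{S}}
\newcommand{\rmT}{\mathrm{T}}
\newcommand{\D}{\mathrm{d}}
\newcommand{\lf}{\mathrm{lf}}
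\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\bs}{\backslash}

\begin{document}

\title[Area enlargeability and K-cowaist]{Arithmetic divisors, area enlargeability, and K-cowaist}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Enlargeability, area enlargeability and infinite K-cowaist are three classical ways in which a closed manifold can be too large to carry positive scalar curvature. We prove that they are different. In every dimension $n\ge4$ we construct a closed spin manifold that is area enlargeable, by finite coverings, but not enlargeable. In fact all its coverings, finite or infinite, have uniformly bounded real filling radius. Secondly, we construct in every dimension $n\ge4$ a closed spin manifold of infinite K-cowaist that is not area enlargeable, and we show that a product of two closed area enlargeable manifolds need not be area enlargeable. No such examples exist in dimensions two and three. The construction uses disjoint totally geodesic divisors in an arithmetic quotient of the symmetric space of $\SO(4,2)$, property (T), and Deligne's central extension of $\Sp(4,\ZZ)$.
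\end{abstract}

\maketitle

\section{Introduction}\label{S:intro}

Let $M$ be a closed connected oriented Riemannian manifold of dimension $n\ge2$. A basic way to exclude positive scalar curvature (PSC) on $M$ is to compare its coverings with the unit sphere $\rmS^n$. Give a covering $\bar M\to M$ the lifted metric, and let $f:\bar M\to\rmS^n$ be a smooth map which is locally constant at infinity, that is, outside a compact set. Its degree is $\int_{\bar M}f^*\omega$, where $\omega$ is the volume form normalized to have integral one. We call $f$ \emph{$\varepsilon$-contracting} if $|\D f|\le\varepsilon$, and \emph{$\varepsilon$-area-contracting} if $|\Lambda^2\D f|\le\varepsilon$. The following notions are due to Gromov and Lawson \cite{GL80,GL83}.

\begin{definition}\label{D:enlarg}
The manifold $M$ is \emph{enlargeable} (resp.\ \emph{area enlargeable}) if for every $\varepsilon>0$ some covering of $M$ admits an $\varepsilon$-contracting (resp.\ $\varepsilon$-area-contracting) map to $\rmS^n$ which is locally constant at infinity and has non-zero degree. We add the word \emph{finitely} if the coverings can be chosen finite.
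\end{definition}

The curvature of a bundle pulled back by $f$ is controlled by $\Lambda^2\D f$ alone. This is why area enlargeable spin manifolds have no PSC metric \cite{GL83}. Gromov \cite{Gromov96} went one step further and kept only the bundle. For even $n$, he says that $M$ has \emph{infinite K-cowaist} (originally, K-area) if it carries Hermitian bundles $E$ of finite rank with a non-zero Chern number and with arbitrarily small curvature $\|R^E\|$; see also \cite{BaerHanke}. For odd $n$, Shi \cite{Shi} asks for pairs $(E;\rho)$ with $\rho:M\to U(l)$, such that some number
\[
\int_M\ch_{\gamma_1}(E)\wedge\dots\wedge\ch_{\gamma_{j-1}}(E)\wedge\ch_{\gamma_j}(\rho)
\]
is non-zero and $\|R^E\|+\|R^\rho\|$ is arbitrarily small, where $R^\rho=\frac14(\rho^{-1}\D\rho)^2$. In both parities, infinite K-cowaist obstructs PSC on spin manifolds. None of these properties depends on the metric of $M$.

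Enlargeable manifolds are area enlargeable, and finitely area enlargeable manifolds of even dimension have infinite K-cowaist. It is natural to ask whether anything is gained at either step. For one fixed metric the difference between length and area is plain: the product of a short circle with a huge torus has an area-contracting map of degree one to the sphere, but no contracting one. Definition~\ref{D:enlarg}, however, allows us to unwind the circle. As far as we know, it has been undecided since \cite{GL83} whether a closed area enlargeable manifold must be enlargeable. Our main result answers this question in the negative.

\begin{theorem}[cf.\ Theorems~\ref{T:area} and \ref{T:filling}]\label{IntroT:A}
For every $n\ge4$ there is a closed spin $n$-manifold $M$ with the following properties.
\begin{enumerate}
\item $M$ is finitely area enlargeable and has infinite K-cowaist.
\item $M$ is not enlargeable. Moreover, the coverings of $M$ have uniformly bounded real filling radius (Definition~\ref{D:filling}).
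\end{enumerate}
\end{theorem}

The bound on the filling radius excludes more than maps to spheres. Bundles of small curvature are often produced from slowly varying projections on a covering. For our examples this is impossible, whatever the rank.

\begin{corollary}\label{IntroC:Lip}
For $M$ as in Theorem~\ref{IntroT:A} there is $\varepsilon>0$ with the following property. Let $\bar M$ be any covering of $M$, let $l\ge1$, and let $P$ be a smooth map from $\bar M$ to the orthogonal projections of $\CC^l$, locally constant at infinity. If $|\D P|\le\varepsilon$ in the operator norm, then all Chern numbers of the bundle $\operatorname{im}P$ vanish.
\end{corollary}

The same construction also separates area enlargeability from infinite K-cowaist.

\begin{theorem}[cf.\ Proposition~\ref{P:Kcw} and Theorem~\ref{T:not area}]\label{IntroT:B}
For every $n\ge4$ there is a closed spin $n$-manifold of infinite K-cowaist which is not area enlargeable. Furthermore, there are two closed finitely area enlargeable spin manifolds whose product is not area enlargeable.
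\end{theorem}

\begin{remark}\label{R:dim}
The bound $n\ge4$ is optimal in both theorems. A closed oriented manifold of dimension two or three is spin, and it either is finitely enlargeable or admits a PSC metric. In dimension three this follows from geometrization; see \cite{KN}.
\end{remark}

\begin{remark}\label{R:earlier}
The closest earlier result is due to Brunnbauer and Hanke \cite{BrHa}, who used Higman's group to construct rationally essential manifolds that are not enlargeable. We follow them in working with a homology class of the fundamental group, and in exploiting a shortage of finite quotients. Their obstruction is the vanishing of a lifted class in locally finite homology, which does not distinguish length from area. If bundles of Hilbert modules are admitted in the definition of K-cowaist, as in \cite{Hanke}, then examples in the spirit of the first part of Theorem~\ref{IntroT:B} can be obtained from \cite{BrHa} and \cite{HS08}. Our bundles have finite rank, as in Gromov's definition.
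\end{remark}

\begin{remark}\label{R:psc}
Several recent results on scalar curvature without a spin assumption concern lengths: the obstruction for enlargeable metrics \cite{CS}, Llarull's theorem for distance non-increasing maps \cite{WWXZ}, and the bound on the Urysohn width \cite{OAwidth}. Theorem~\ref{IntroT:A} shows that largeness in area cannot be converted into largeness in length by passing to coverings. We do not claim a new obstruction to PSC. Closed area enlargeable manifolds are rationally essential \cite{HS06,HS07}, and by \cite{OAiness} no rationally essential manifold admits a PSC metric.
\end{remark}

The idea of the construction is to produce a short circle that cannot be unwound. We build a circle bundle $X\to B$, where $\pi_1(B)$ is an HNN extension of a lattice in $\SO(4,2)$ along the stabilizers of two disjoint divisors. The fundamental class of $M$ comes from the torus that lies over the stable letter. By property (T), a covering can see this torus only if it contains a compact lift of a divisor. By Deligne's theorem \cite{Deligne}, the fibres of $X$ then close up after a bounded number of turns, and this rules out contracting maps. On the other hand, the equation of the divisor trivializes the circle bundle over an end of the corresponding covering. This gives an angle function with bounded gradient. Together with slowly varying functions it yields area-contracting maps. A product of two such examples contains tori of bounded area that cannot be unwound, and these rule out area-contracting maps.

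Totally geodesic divisors for $\SO(n,2)$ were combined with non-residually finite central extensions by Toledo \cite{Toledo}, for a different purpose. The use of congruence conditions to separate such subspaces goes back to Millson \cite{Millson}.

\subsection*{Organization of this paper}
Section~\ref{S:bundle} constructs the circle bundle and the manifolds. Section~\ref{S:area} produces the area-contracting maps and the bundles of small curvature. Section~\ref{S:coverings} studies the coverings in which the fundamental class survives. Section~\ref{S:small} proves the non-existence statements and completes the proofs.

\section{An arithmetic circle bundle}\label{S:bundle}

\subsection{The lattice and its divisors}\label{SS:lattice}

Equip $\RR^6$ with the form
\[
\la a,b\ra=a_1b_1+a_2b_2+a_3b_3+a_4b_4-a_5b_5-a_6b_6,
\]
extended bilinearly to $\CC^6$, and let $e_1,\dots,e_6$ be the standard basis. Let $G=\SO_0(4,2)$ be the identity component of the isometry group, and put
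\[
\Delta=\{g\in G\cap\GL_6(\ZZ)\mid g\equiv1\bmod 3\}.
\]
This is a finitely presented lattice in $G$ \cite[Chapter~4]{PR}. Since $G$ is simple of real rank two, $\Delta$ has property (T) \cite[Chapter~1]{BHV}.

Put $\lambda=e_1$ and $\nu=e_2+e_5$, so that $\la\lambda,\lambda\ra=1$ and $\la\nu,\nu\ra=\la\lambda,\nu\ra=0$. The map
\[
\tau(a)=a+2\la a,\lambda\ra\nu-2\la a,\nu\ra(\lambda+\nu)
\]
is a unipotent integral isometry. Hence it lies in $G$ and normalizes $\Delta$. Set
\[
\lambda'=\tau\lambda=e_1+2e_2+2e_5,\qquad K=\operatorname{Stab}_\Delta(\lambda),\qquad K'=\operatorname{Stab}_\Delta(\lambda')=\tau K\tau^{-1}.
\]
The group $K$ is an arithmetic subgroup of $\SO_0(3,2)$, and in particular it is finitely generated.

\begin{lemma}\label{L:disjoint}
We have $\lambda\notin\Delta\lambda'$. If $\mu\in\Delta\lambda\cup\Delta\lambda'$ and $\mu\ne\lambda$, then $a=\lambda-\la\lambda,\mu\ra\mu$ satisfies $a\ne0$ and $\la a,a\ra\le0$.
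\end{lemma}

\begin{proof}
The first claim holds because $\lambda\not\equiv\lambda'\bmod3$. The vector $\mu$ is congruent to $\lambda$ or to $\lambda'$ modulo $3$. So $\mu\neq-\lambda$, and $\la\lambda,\mu\ra\equiv1\bmod3$ is a non-zero integer. Thus $\la a,a\ra=1-\la\lambda,\mu\ra^2\le0$. Finally, $a=0$ would force $\mu=\pm\lambda$.
\end{proof}

Let $\calP\subset\CC^6$ be the $G$-orbit of $w_0=e_5+ie_6$. Then $\calP\cong G/\SO(4)$, and we fix a $G$-invariant Riemannian metric on it. The circle $\RR/\ZZ$ acts freely on $\calP$ by $s\cdot w=e^{2\pi is}w$, commuting with $G$. The quotient
\[
\calD=G/(\SO(4)\times\SO(2))
\]
is the symmetric space of $G$, so it is contractible. We write $[w]\in\calD$ for the class of $w\in\calP$.

For $a\in\RR^6$ define $h_a:\calP\to\CC$ by $h_a(w)=\la w,a\ra$. For $\mu\in G\lambda$, the \emph{divisor}
\[
\calD_\mu=\{[w]\mid h_\mu(w)=0\}
\]
is a copy of the symmetric space of $\SO_0(3,2)$, so it is contractible too. The expression
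\begin{equation}\label{E:majorant}
|a|_w^2=\la a,a\ra+2|h_a(w)|^2
\end{equation}
is the standard Euclidean norm squared when $w=w_0$. By homogeneity it is positive definite for every $w$.

\begin{lemma}\label{L:gradient}
There is a constant $C_0$ with the following property. Suppose that either $a\ne0$ and $\la a,a\ra\le0$, or $\la a,a\ra=1$ and $|h_a(w)|\ge1$. Then $h_a(w)\ne0$ and $|\D h_a|\le C_0|h_a|$ at $w$.
\end{lemma}

\begin{proof}
At $w_0$ the differential $\D h_a$ is linear in $a$, so $|\D h_a|\le C|a|_{w_0}$ there. By homogeneity, $|\D h_a|\le C|a|_w$ at every $w$. Under either hypothesis, \eqref{E:majorant} gives $0<|a|_w^2\le3|h_a(w)|^2$.
\end{proof}

\subsection{An HNN extension}\label{SS:HNN}

Define the finitely presented group
\[
Q=\la\,\Delta,t\mid tkt^{-1}=\tau k\tau^{-1}\text{ for }k\in K\,\ra .
\]
There is a homomorphism $Q\to G$ which is the inclusion on $\Delta$ and sends $t$ to $\tau$. Through it, $Q$ acts on $\RR^6$, $\calP$ and $\calD$.

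Let $\calT$ be the Bass--Serre tree of $Q$ \cite{Serre}. Its vertex set is $Q/\Delta$ and its edge set is $Q/K$; the edge $qK$ runs from $q\Delta$ to $qt^{-1}\Delta$. We write $v_0=\Delta$ and $\mathsf e_0=K$ for the base vertex and the base edge. Label the edge $\mathsf e=qK$ by the vector $\lambda_{\mathsf e}=q\lambda$. The edges at $v_0$ are $\delta K$ and $\delta tK$ with $\delta\in\Delta$, and their labels are $\delta\lambda$ and $\delta\lambda'$. So by Lemma~\ref{L:disjoint},
\begin{equation}\label{E:labels}
\lambda_{\mathsf e}\in(\Delta\lambda\cup\Delta\lambda')\setminus\{\lambda\}\qquad\text{for every edge $\mathsf e\ne\mathsf e_0$ at $v_0$.}
\end{equation}

\begin{lemma}\label{L:separable}
The subgroup $K$ is an intersection of subgroups of finite index in $Q$.
\end{lemma}

\begin{proof}
Let $\Delta_N$, $K_N$, $K_N'$ be the images of $\Delta$, $K$, $K'$ in $\GL_6(\ZZ/N)$. Conjugation by $\tau$ maps $K_N$ onto $K_N'$, so $Q$ maps onto the corresponding HNN extension $Q_N$ of $\Delta_N$. If $\delta\in\Delta\setminus K$, then $\delta\lambda\not\equiv\lambda\bmod N$ for large $N$, and so the image of $\delta$ is not in $K_N$. The same holds for $K'$.

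Write a given $q\in Q\setminus K$ as a reduced word. By the above, this word stays reduced in $Q_N$ for large $N$, and by Britton's lemma its image lies outside $K_N$. The group $Q_N$ is virtually free, hence residually finite, and $K_N$ is finite. So some finite quotient of $Q_N$ separates the image of $q$ from $K_N$.
\end{proof}

\subsection{The circle bundle}\label{SS:circle}

Choose a closed connected Riemannian manifold $B$ with $\pi_1(B)=Q$, and let $\tilde B$ be its universal covering. Since $\calT$ is contractible, there is a $Q$-equivariant map $p:\tilde B\to\calT$. We may assume that it is smooth near the preimages of the midpoints of the edges, and transverse to these midpoints.

Let $\Sigma_{\mathsf e}\subset\tilde B$ be the preimage of the midpoint of $\mathsf e$. For a vertex $v$, let $B_v\subset \tilde B$ be the preimage of the union of the closed half-edges at $v$. The $\Sigma_{\mathsf e}$ project to a closed co-oriented hypersurface $\Sigma\subset B$. We have $K\bs\Sigma_{\mathsf e_0}=\Sigma$, and $\Delta\bs B_{v_0}$ is $B$ cut open along $\Sigma$. Both quotients are compact; they need not be connected.

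The divisors and $\calD$ are contractible. Hence there is a smooth $Q$-equivariant map $\Phi:\tilde B\to\calD$ such that
\begin{equation}\label{E:Phi}
\Phi(\Sigma_{\mathsf e})\subset\calD_{\lambda_{\mathsf e}}\qquad\text{for every edge }\mathsf e.
\end{equation}
Indeed, one first chooses a section over $\Sigma$ of the bundle with fibres $\calD_{\lambda_{\mathsf e}}$, and then extends it to a section of $Q\bs(\tilde B\times\calD)\to B$. Put
\[
\hat X=\{(b,w)\in\tilde B\times\calP\mid\Phi(b)=[w]\},\qquad X=Q\bs\hat X .
\]
Then $X$ is a closed manifold and $X\to B$ is a principal circle bundle. We fix a Riemannian metric on $X$.

As $\calD$ is contractible, $\pi_1(\calP)$ is infinite cyclic, generated by the class $\zeta$ of a circle orbit. Let $\hat G$ be the group of all lifts of elements of $G$ to the universal covering of $\calP$. It is a covering group of $G$, with central kernel $\la\zeta\ra$. The universal covering of $X$ is obtained by pulling back the universal covering of $\calP$ to $\hat X$. Therefore $\Gamma=\pi_1(X)$ is the fibre product $Q\times_G\hat G$, and we have a central extension
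\[
1\longrightarrow\la\zeta\ra\longrightarrow\Gamma\longrightarrow Q\longrightarrow1,
\]
in which $\zeta$ is the class of the fibre of $X$.

We shall use the following theorem.

\begin{theorem}[Deligne \cite{Deligne}]\label{T:Deligne}
Let $\widetilde{\Sp}(4,\ZZ)$ be the preimage of $\Sp(4,\ZZ)$ in the universal covering group $\widetilde{\Sp}(4,\RR)$, and let $z$ generate the central subgroup $\pi_1(\Sp(4,\RR))\cong\ZZ$. Every subgroup of finite index in $\widetilde{\Sp}(4,\ZZ)$ contains $z^2$.
\end{theorem}

\begin{lemma}\label{L:Deligne}
There is an integer $m\ge1$ with the following property. If $K_1\le K$ has finite index and $\hat K_1$ is its preimage in $\Gamma$, then $\zeta^m\in[\hat K_1,\hat K_1]$.
\end{lemma}

\begin{proof}
The preimage $\hat K$ of $K$ in $\Gamma$ is identified with the preimage of $K$ in $\hat G$. The form on $\lambda^\perp$ has dimension $5$ and Witt index $2$ over $\QQ$, so its spin group is $\QQ$-isomorphic to $\Sp_4$. We get a double covering $\Sp(4,\RR)\to\SO_0(3,2)\subset G$, under which the image of $\Sp(4,\ZZ)$ is commensurable with $K$ \cite[Theorem~4.1]{PR}. It lifts to a homomorphism $\widetilde{\Sp}(4,\RR)\to\hat G$, which sends $z$ to some $\zeta^j$.

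We have $j\ne0$. Indeed, $\pi_1(\Sp(4,\RR))$ has finite index in $\pi_1(\SO_0(3,2))$, and the loop of rotations of the plane spanned by $e_5,e_6$ moves $w_0$ once around its circle orbit. Put $m=2|j|$.

The preimage in $\widetilde{\Sp}(4,\ZZ)$ of a finite index subgroup of $\hat K$ has finite index. By Theorem~\ref{T:Deligne}, every finite index subgroup of $\hat K$ therefore contains $\zeta^m$. The abelianization of $\hat K_1$ is finitely generated, hence residually finite. So $\zeta^m$ is trivial in it.
\end{proof}

\subsection{The manifolds}\label{SS:manifolds}

Let $y:\rmS^1\to B$ be a smooth loop which represents $t$ and is transverse to $\Sigma$. Its intersection number with $\Sigma$ is $\pm1$, because $p$ induces a map from $B$ to the circle $Q\bs\calT$ that sends $t$ to a generator. The pull-back $T_y=y^*X$ is a trivial circle bundle over a circle. Let $\sigma_y:T_y\to X$ be the natural map.

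For $k\in\{1,2\}$ and $n\ge2k$ put
\[
Y_{k,n}=X^k\times\rmT^{n-2k},\qquad
\sigma=(\sigma_y)^k\times\id:\ T=(T_y)^k\times\rmT^{n-2k}\longrightarrow Y_{k,n}.
\]
Here $T$ is an $n$-torus, which we orient. We write $\zeta_i\in\pi_1(Y_{k,n})$, $1\le i\le k$, for the central element $\zeta$ of the $i$-th factor.

\begin{definition}\label{D:type}
A closed connected oriented $n$-manifold $M$, $n\ge4$, is \emph{of type $k$} if there is a smooth map $\varphi:M\to Y_{k,n}$ which induces an isomorphism of fundamental groups and satisfies $\varphi_*[M]=\sigma_*[T]$.
\end{definition}

\begin{lemma}\label{L:exist}
For every $n\ge4$ there are spin $n$-manifolds of type $1$ and of type $2$. The product of two manifolds of type $1$, suitably oriented, is of type $2$.
\end{lemma}

\begin{proof}
Start with $\sigma:T\to Y_{k,n}$ and a spin structure on $T$. After connected sums with copies of $\rmS^1\times\rmS^{n-1}$, the map becomes surjective on $\pi_1$. Since $\pi_1(Y_{k,n})$ is finitely presented, the kernel is normally generated by finitely many disjoint embedded circles. Perform surgery on them, using the framings for which the spin structure extends over the trace. As $n\ge4$, the resulting map is an isomorphism on $\pi_1$. These operations do not change the class in $H_n(Y_{k,n})$. The last assertion follows from $Y_{1,n}\times Y_{1,n'}=Y_{2,n+n'}$.
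\end{proof}

Given a covering $\bar Y$ of $Y=Y_{k,n}$, we denote by $\bar\varphi:\bar M\to\bar Y$ and $\bar\sigma:\bar T\to\bar Y$ the pull-backs of $\varphi$ and $\sigma$. These maps are proper, and $\bar T$ may be disconnected. Every covering of $M$ arises in this way. Replacing each simplex of a chain by the sum of all its lifts, we obtain
\begin{equation}\label{E:transfer}
\bar\varphi_*[\bar M]=\bar\sigma_*[\bar T]\quad\text{in }H_n^{\lf}(\bar Y;\RR).
\end{equation}
Here $H^{\lf}_n(\bar Y;\RR)$ is locally finite homology, the dual space of the compactly supported cohomology $H^n_c(\bar Y;\RR)$.

\section{Area-contracting maps}\label{S:area}

\subsection{An angle function}\label{SS:angle}

In this subsection we work on the coverings
\[
\bar B=K\bs\tilde B,\qquad \bar X=K\bs\hat X .
\]
The midpoint of $\mathsf e_0$ divides $\calT$ into two $K$-invariant halves, $\calT_-\ni v_0$ and $\calT_+$. Correspondingly $\bar B=\bar B_-\cup\bar B_+$, where the two closed pieces meet along the compact hypersurface $\bar\Sigma=K\bs\Sigma_{\mathsf e_0}$.

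\begin{proposition}\label{P:angle}
There are a compact set $C\subset\bar B_-$ containing $\bar\Sigma$, a constant $C_1$, and a locally $C_1$-Lipschitz map
\[
\theta:\bar X|_{\bar B_-\setminus C}\longrightarrow\rmS^1
\]
which has degree one on every fibre.
\end{proposition}

\begin{proof}
We attach a vector $a(v)$ to every vertex $v\in\calT_-$. Put $a(v_0)=\lambda$. For $v\ne v_0$, let $\mathsf e\ne\mathsf e_0$ be the first edge of the geodesic from $v_0$ to $v$, and put
\[
a(v)=\lambda-\la\lambda,\lambda_{\mathsf e}\ra\lambda_{\mathsf e}.
\]
Then $a(kv)=k\,a(v)$ for $k\in K$. Define a function on the part of $\hat X$ over $p^{-1}(\calT_-)$ by
\[
H(b,w)=h_{a(v)}(w)\qquad\text{for }b\in B_v .
\]
The definitions agree on each $\Sigma_{\mathsf e}$. This is clear if $\mathsf e$ does not contain $v_0$, since then both endpoints carry the same vector. If $\mathsf e$ contains $v_0$, the two vectors differ by a multiple of $\lambda_{\mathsf e}$, and $h_{\lambda_{\mathsf e}}(w)=0$ by \eqref{E:Phi}. So $H$ is continuous and piecewise smooth. It is $K$-invariant, and $H(b,e^{2\pi is}w)=e^{2\pi is}H(b,w)$.

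The projection $\hat X\to\calP$ is equivariant and $X$ is compact, so this projection has bounded differential. By \eqref{E:labels} and Lemmas~\ref{L:disjoint} and \ref{L:gradient}, there is a constant $C_1$ such that
\begin{equation}\label{E:H}
H\ne0\quad\text{and}\quad|\D H|\le C_1|H|
\end{equation}
over $B_v$ for every $v\ne v_0$, and also at the points over $B_{v_0}$ where $|H|\ge1$.

It remains to see that the set of points over $B_{v_0}$ where $|H|\le1$ is compact modulo $K$. Choose a compact set $\mathcal F$ whose $\Delta$-translates cover $\hat X|_{B_{v_0}}$. Suppose that $|H(\delta b,\delta w)|\le1$ with $\delta\in\Delta$ and $(b,w)\in\mathcal F$. Then $\mu=\delta^{-1}\lambda$ is an integral vector with $\la\mu,\mu\ra=1$ and $|h_\mu(w)|\le1$, so that $|\mu|_w^2\le3$. Since $w$ ranges over a compact set, there are finitely many such $\mu$. Hence there are finitely many such cosets $K\delta$.

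Let $C$ be the image of this set in $\bar B_-$. It contains $\bar\Sigma$, because $H$ vanishes over $\Sigma_{\mathsf e_0}$. By \eqref{E:H}, the map $\theta=H/|H|$ has the required properties.
\end{proof}

\subsection{Maps to spheres}\label{SS:spheres}

\begin{proposition}\label{P:maps}
Let $n\ge2$ and $\varepsilon>0$. There are a finite covering $Y'$ of $Y_{1,n}=X\times\rmT^{n-2}$ and a smooth $\varepsilon$-area-contracting map $F:Y'\to\rmS^n$ such that
\[
\int_{T'}(\sigma')^*F^*\omega=\pm1,
\]
where $\sigma':T'\to Y'$ is the pull-back of $\sigma$.
\end{proposition}

\begin{proof}
We first construct $F$ on the infinite covering $\bar Y=\bar X\times\RR^{n-2}$. Let
\[
U=(1,2)\times\rmS^1\times(1,2)^{n-2},
\]
and fix a smooth map $\Xi:U\to\rmS^n$ of degree one which equals a base point outside a compact set.

Put $u_0=\dist(\,\cdot\,,C\cup\bar B_+)$ on $\bar B$. Since $\bar\Sigma\subset C$, the sets $\{c\le u_0\le c'\}$ with $c>0$ are compact subsets of $\bar B_-\setminus C$. Choose a smooth function $u$ with $|u-u_0|\le1$ and $|\D u|\le2$ \cite{GW}. Let $R\ge2$. The band
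\[
A_R=\{R\le u\le2R\}
\]
is a compact subset of $\bar B_-\setminus C$. Over a neighbourhood of $A_R$, replace $\theta$ by a uniformly close smooth map $\theta'$ with $|\D\theta'|\le2C_1$. It still has degree one on the fibres. Writing $s\in\RR^{n-2}$ for the second coordinate of $\bar Y$, define
\[
F=\Xi\big(u/R,\ \theta',\ s/R\big)
\]
where $u/R\in(1,2)$ and $s/R\in(1,2)^{n-2}$, and let $F$ be the base point elsewhere. This is a smooth map, constant outside a compact set.

Among the differentials of the $n$ arguments of $\Xi$, one is bounded independently of $R$, and all the others are $O(1/R)$. The wedge product of two different ones is therefore $O(1/R)$. Hence $F$ is $\varepsilon$-area-contracting for large $R$.

Next we compute the integral. In $H^n_c(U)$, the form $\Xi^*\omega$ is cohomologous to a product of compactly supported one-forms of integral one on the $n$ factors. Let $\beta(x)\,\D x$ be the form on the first factor. The manifold $\bar T$ fibres over the pull-back $\bar y:y^*\bar B\to\bar B$ of the loop $y$, with fibre $\rmS^1\times\RR^{n-2}$. Integration over these fibres gives
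\[
\int_{\bar T}\bar\sigma^*F^*\omega=\pm\int_{\bar y}\D\eta,\qquad\text{where }\ \eta=\int_{-\infty}^{u/R}\beta(x)\,\D x .
\]
The function $\eta$ agrees with the characteristic function of $\bar B_-$ outside a compact set. So the last integral is, up to sign, the intersection number of $\bar y$ with $\bar\Sigma$. Since $\bar\Sigma$ projects diffeomorphically onto $\Sigma$, this is the intersection number of $y$ with $\Sigma$, which is $\pm1$.

Finally we pass to a finite covering, following Scott \cite{Scott}. Choose a compact set $S\subset\tilde B$ whose image in $\bar B$ is a neighbourhood of $A_R$. Only finitely many $q\in Q$ satisfy $qS\cap S\ne\emptyset$. By Lemma~\ref{L:separable}, there is a subgroup $Q_1\supset K$ of finite index in $Q$ which contains none of these elements, except those in $K$. Then a neighbourhood of $A_R$ embeds into $Q_1\bs\tilde B$. For an integer $L>3R$, the covering map
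\[
\bar Y\longrightarrow Y'=(Q_1\bs\hat X)\times(\RR/L\ZZ)^{n-2}
\]
is thus injective near the set where $F$ differs from the base point. Transplant $F$ to $Y'$ and extend it by the base point. This changes neither the bound on $\Lambda^2\D F$ nor the integral.
\end{proof}

\begin{theorem}\label{T:area}
Every manifold of type $1$ is finitely area enlargeable.
\end{theorem}

\begin{proof}
Compose the map $F$ of Proposition~\ref{P:maps} with the lift of $\varphi$. The lift has the same Lipschitz constant as $\varphi$, and by \eqref{E:transfer} the composition has degree $\pm1$.
\end{proof}

\subsection{Bundles of small curvature}\label{SS:Kcw}

\begin{proposition}\label{P:Kcw}
Every manifold of type $1$ or $2$ has infinite K-cowaist.
\end{proposition}

\begin{proof}
Apply Proposition~\ref{P:maps} with $n=2$. Pull back by $F$ the line bundle on $\rmS^2$ whose Chern form is $\omega$, and take the direct image under the finite covering $Y'\to X$. We obtain a Hermitian bundle $E_X$ of finite rank on $X$ with
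\[
\|R^{E_X}\|=O(\varepsilon),\qquad\int_{T_y}\sigma_y^*\ch_1(E_X)=\pm1 .
\]
Large finite coverings of $\rmT^2$ give bundles on $\rmT^2$ with the same two properties.

Write $Y_{k,n}$ as a product of copies of $X$ and of $\rmT^2$, with one additional circle if $n$ is odd. Let $E$ be the pull-back under $\varphi$ of the exterior tensor product of the above bundles. Then $\|R^E\|=O(\varepsilon)$. If $n$ is even, the equality $\varphi_*[M]=\sigma_*[T]$ gives $\int_M\ch_{n/2}(E)=\pm1$. If $n$ is odd, let $\rho:M\to U(1)$ be the composition of $\varphi$ with the projection to the additional circle. Then $R^\rho=0$ and $\int_M\ch_{(n-1)/2}(E)\wedge\ch_1(\rho)=\pm1$.
\end{proof}

\section{Coverings in which the fundamental class survives}\label{S:coverings}

\subsection{Compactly supported classes of degree one}\label{SS:H1}

For a set $\Omega$, let $\RR[\Omega]$ be the space of finitely supported real functions on $\Omega$. The first half of the next proof is a form of the familiar fact that Kazhdan groups have no subgroups of codimension one \cite{NR}.

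\begin{lemma}\label{L:H1}
Let $\Lambda_Q\le Q$ be a subgroup with $H^1_c(\Lambda_Q\bs\tilde B;\RR)\ne0$. Then some conjugate of $\Lambda_Q$ contains a finite index subgroup of $K$.
\end{lemma}

\begin{proof}
Put $\Omega=Q/\Lambda_Q$. Since $B$ is compact,
\[
H^1_c(\Lambda_Q\bs\tilde B;\RR)=H^1(B;\RR[\Omega])=H^1(Q;\RR[\Omega]).
\]
Suppose that the conclusion fails. Then $K$ has no finite orbit on $\Omega$, and neither does its conjugate $K'=tKt^{-1}$. Let $c:Q\to\RR[\Omega]$ be a cocycle. We show that it is a coboundary.

By property (T) and the Delorme--Guichardet theorem \cite[Theorem~2.12.4]{BHV}, there is $\xi\in\ell^2(\Omega)$ with $c(\delta)=\delta\xi-\xi$ for all $\delta\in\Delta$. Consider the Schreier graph of $\Omega$ for a finite generating set of $\Delta$. The function $\xi$ takes different values at the two ends of only finitely many edges. Delete these edges. Then $\xi$ is constant on each remaining component, so it vanishes on the infinite ones. A finite component must be adjacent to a deleted edge, because all $\Delta$-orbits are infinite. So there are only finitely many finite components, and $\xi\in\RR[\Omega]$.

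After subtracting the coboundary of $\xi$, we may assume that $c$ vanishes on $\Delta$. For $k\in K$ and $k'=tkt^{-1}$ we then have
\[
c(t)=c(tk)=c(k't)=k'c(t).
\]
Thus $c(t)$ is finitely supported and $K'$-invariant. Hence $c(t)=0$, and $c=0$.
\end{proof}

\subsection{The fibres close up}\label{SS:close}

The following proposition is the source of all our non-existence results. The integer $m$ is the one from Lemma~\ref{L:Deligne}; in particular it does not depend on the covering.

\begin{proposition}\label{P:close}
Let $\bar Y$ be the connected covering of $Y=Y_{k,n}$ corresponding to a subgroup $\Lambda\le\pi_1(Y)$. If $\bar\sigma_*[\bar T]\ne0$ in $H_n^{\lf}(\bar Y;\RR)$, then $\zeta_i^m\in\Lambda$ for $1\le i\le k$.
\end{proposition}

\begin{proof}
There is a closed compactly supported $n$-form $\alpha$ on $\bar Y$ with $\int_{\bar T}\bar\sigma^*\alpha\ne0$.

Assume first that $k=1$. Then $Y=X\times\rmT^{n-2}$ is a principal $\rmT^{n-1}$-bundle over $B$, and the kernel of $\pi_1(Y)\to Q$ is the central subgroup $Z=\la\zeta\ra\times\ZZ^{n-2}$. Let $\Lambda_Q$ be the image of $\Lambda$ in $Q$. The covering $\bar Y$ is a principal bundle over $\Lambda_Q\bs\tilde B$ with connected structure group $\RR^{n-1}/(\Lambda\cap Z)$, and $\bar T$ is the pull-back of this bundle along the full lift $\bar y$ of $y$.

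Integrating $\alpha$ over the fibres gives a closed compactly supported one-form on $\Lambda_Q\bs\tilde B$ whose integral along $\bar y$ is non-zero. As $\bar y$ is a proper map from a one-manifold without boundary, this form is non-zero in $H^1_c$. By Lemma~\ref{L:H1}, after conjugating $\Lambda$ we may assume that $\Lambda_Q$ contains a subgroup $K_1$ of finite index in $K$. The conjugation is harmless, since $\zeta$ is central.

The group $\Lambda_1=\Lambda\cap(\hat K_1\times\ZZ^{n-2})$ maps onto $K_1$. Hence $\hat K_1\times\ZZ^{n-2}=\Lambda_1Z$. Since $Z$ is central, Lemma~\ref{L:Deligne} gives
\[
\zeta^m\in[\hat K_1,\hat K_1]=[\Lambda_1,\Lambda_1]\subset\Lambda .
\]

Now let $k=2$. The map $\sigma$ factors through
\[
\id\times\sigma_y\times\id:\ X\times T_y\times\rmT^{n-4}\longrightarrow X\times X\times\rmT^{n-4},
\]
and the domain is $Y_{1,n}$. Pull back $\bar Y$ and $\alpha$ along this map. The form stays compactly supported, and on some component of the pulled back covering it has non-zero integral over the lifted torus. By the case $k=1$, the fundamental group of that component contains $\zeta^m$. This group maps into a conjugate of $\Lambda$, and $\zeta$ maps to the central element $\zeta_1$. So $\zeta_1^m\in\Lambda$. Exchanging the two factors gives $\zeta_2^m\in\Lambda$.
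\end{proof}

\section{Non-existence of contracting maps}\label{S:small}

A map of non-zero degree has non-zero degree on some component of its domain. So it is enough to consider connected coverings in this section.

\subsection{The filling radius of coverings}\label{SS:filling}

Let $N$ be a closed connected manifold, and fix a word metric on $\pi=\pi_1(N)$. For $\Lambda\le\pi$, give $\Lambda\bs\pi$ the quotient metric. Let $\calR_r(\Lambda)$ be its Rips complex, whose simplices are the non-empty subsets of diameter at most $r$. This complex is locally finite.

A \emph{cut-off function} is a continuous compactly supported function $\chi\ge0$ on $\tilde N$ with $\sum_{g\in\pi}\chi(g^{-1}x)=1$ for all $x$. It defines a proper map
\[
\kappa:\Lambda\bs\tilde N\longrightarrow\calR_r(\Lambda),\qquad\kappa(\Lambda x)=\sum_{g\in\pi}\chi(g^{-1}x)\,\Lambda g ,
\]
provided that $r$ is large enough. The required size of $r$ depends on $\chi$, but not on $\Lambda$.

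\begin{definition}\label{D:filling}
The coverings of a closed connected oriented $n$-manifold $M$ have \emph{uniformly bounded real filling radius} if there are $\chi$ and $r$ such that
\[
\kappa_*[\Lambda\bs\tilde M]=0\quad\text{in }H_n^{\lf}(\calR_r(\Lambda);\RR)\qquad\text{for all }\Lambda\le\pi_1(M).
\]
\end{definition}

This is a combinatorial form of a uniform bound for Gromov's filling radius \cite{Gromov83}, with real coefficients. The choice of $\chi$ is immaterial, because two choices are joined by a linear homotopy after $r$ is increased.

\begin{theorem}\label{T:filling}
The coverings of a manifold $M$ of type $1$ have uniformly bounded real filling radius.
\end{theorem}

\begin{proof}
Let $Y=Y_{1,n}$. The circle action on $X$ lifts to an action of $\RR$ on $\tilde Y$. This action commutes with $\pi_1(Y)$, and its time-one map is $\zeta$. Starting from any cut-off function $\chi_0$ on $\tilde Y$, define another one by
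\[
\chi(x)=\frac1m\int_0^m\chi_0(s\cdot x)\,\D s .
\]
Choose $r$ so large that the associated maps $\kappa_Y:\bar Y=\Lambda\bs\tilde Y\to\calR_r(\Lambda)$ are defined. On $\tilde M$ we use the cut-off function $\chi\circ\tilde\varphi$, so that $\kappa_M=\kappa_Y\circ\bar\varphi$. By \eqref{E:transfer},
\[
(\kappa_M)_*[\bar M]=(\kappa_Y)_*\bar\sigma_*[\bar T].
\]
If $\bar\sigma_*[\bar T]=0$, we are done. Otherwise $\zeta^m\in\Lambda$ by Proposition~\ref{P:close}. The action of $\RR$ on $\bar Y$ is then $m$-periodic, and by the choice of $\chi$ the map $\kappa_Y$ is constant on its orbits. So $\kappa_Y\circ\bar\sigma$ factors, by proper maps, through the orbit space $\bar T/\RR$. This is a manifold of dimension $n-1$, so the image of $[\bar T]$ vanishes.
\end{proof}

\begin{lemma}\label{L:Lip}
Suppose that the coverings of $M$ have uniformly bounded real filling radius, and that $n=\dim M\ge2$. Then there is $\varepsilon>0$ with the following property. Let $V$ be a finite dimensional normed space, and let $N\subset V$ be a compact submanifold which is a retract of its open $\frac12$-neighbourhood. Let $f:\bar M\to N$ be smooth and locally constant at infinity, with $|\D f|\le\varepsilon$. Then $\int_{\bar M}f^*\alpha=0$ for every closed $n$-form $\alpha$ on $N$.
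\end{lemma}

\begin{proof}
Let $\bar M=\Lambda\bs\tilde M$ and fix $x_0\in\tilde M$. Outside a compact set, $f$ takes its values in a finite set $S$, and $\alpha$ defines a class in $H^n(N,S;\RR)$.

Let $f':\calR_r(\Lambda)\to V$ be the map which is affine on simplices and satisfies $f'(\Lambda g)=f(\Lambda gx_0)$. There is a constant $C$, independent of $\Lambda$, with two properties. The points of $\bar M$ corresponding to the vertices of one simplex are at mutual distance at most $C$. The points corresponding to the vertices of the carrier of $\kappa(x)$ are at distance at most $C$ from $x$.

Suppose that $C\varepsilon<\frac12$. Then $f'$, and the linear homotopy from $f$ to $f'\circ\kappa$, stay in the $\frac12$-neighbourhood of $N$. Outside compact sets they take values in $S$. Compose them with the retraction. We find that the class of $f^*\alpha$ in $H^n_c(\bar M;\RR)$ is the pull-back under $\kappa$ of a class in $H^n_c(\calR_r(\Lambda);\RR)$. So it vanishes on $[\bar M]$.
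\end{proof}

\begin{proof}[Proof of Theorem~\ref{IntroT:A} and Corollary~\ref{IntroC:Lip}]
Let $M$ be a spin manifold of type $1$ (Lemma~\ref{L:exist}). The first part of the theorem follows from Theorem~\ref{T:area} and Proposition~\ref{P:Kcw}. The second part follows from Theorem~\ref{T:filling} and from Lemma~\ref{L:Lip} applied to $\rmS^n\subset\RR^{n+1}$.

For the corollary, let $V$ be the space of Hermitian $l\times l$ matrices with the operator norm, and let $N$ be the set of orthogonal projections of a given rank. The spectral projection for the interval $(\frac12,\infty)$ retracts the open $\frac12$-neighbourhood of $N$ onto $N$. Apply Lemma~\ref{L:Lip} to the products of Chern forms of the tautological bundle.
\end{proof}

\subsection{Area-contracting maps on the level of chains}\label{SS:chains}

An area-contracting map can stretch curves enormously, so the interpolation used in Lemma~\ref{L:Lip} is not available for it. We extend it on the level of chains instead. The method is the inductive use of the isoperimetric inequality that is familiar from the work of Almgren and Gromov on sweepouts; see \cite{Gromov83}.

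We need two facts about integral currents in $\rmS^n$ \cite{FF}. For $0<j<n$, every $j$-cycle $z$ bounds a current of mass at most $C_n\mathbf M(z)$, where $\mathbf M$ denotes mass. Every $n$-cycle of mass less than $\operatorname{vol}(\rmS^n)$ is zero.

By a \emph{based complex} we mean a chain complex $\mathcal C$ of free abelian groups with given bases, such that every basis element occurs in the boundary of only finitely many others. Infinite real chains then define $H_*^{\lf}(\mathcal C;\RR)$. We call $\mathcal C$ \emph{$A$-bounded} if the boundary of every basis element has $\ell^1$-norm at most $A$. The cellular chain complexes of the coverings of a finite CW complex are all $A$-bounded, with the same $A$.

\begin{lemma}\label{L:chains}
Let $M$ be a closed oriented Riemannian $n$-manifold, $n\ge3$, with a smooth triangulation, and let $A\ge1$. There is $\varepsilon>0$ with the following property. Let $\bar M$ be a covering of $M$. Let $\mathcal C$ be an $A$-bounded based complex which contains the simplicial chain complex $C_*(\bar M)$ as a based subcomplex, such that all other basis elements have degree at least $3$. If $[\bar M]=0$ in $H_n^{\lf}(\mathcal C;\RR)$, then every $\varepsilon$-area-contracting map $f:\bar M\to\rmS^n$ which is locally constant at infinity has degree zero.
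\end{lemma}

\begin{proof}
Let $\varepsilon\le1$. For $j\ge2$ we have $|\Lambda^j\D f|\le\varepsilon^{j/2}\le\varepsilon$. So pushing forward by $f$ defines a chain map $c$ from $C_*(\bar M)$ to the integral currents of $\rmS^n$, such that in each degree $j\ge2$:
\begin{enumerate}
\item $\mathbf M(c(s))\le C\varepsilon$ for every basis element $s$;
\item $c(s)=0$ for all but finitely many basis elements $s$.
\end{enumerate}
We extend $c$ to $\mathcal C$ in degrees at most $n$, by induction on the degree. Let $s$ be a new basis element of degree $j$, so that $3\le j\le n$. Then $c(\partial s)$ is a cycle of dimension $j-1\ge2$ and of mass at most $AC\varepsilon$. Let $c(s)$ be a filling of mass at most $C_nAC\varepsilon$, and take $c(s)=0$ if $c(\partial s)=0$. Both properties persist, with a new constant $C$ that depends only on $M$ and $A$.

If $\varepsilon$ is small and $s$ has degree $n+1$, then $c(\partial s)$ is an $n$-cycle of mass less than $\operatorname{vol}(\rmS^n)$, so it vanishes. Hence $s\mapsto\int_{c(s)}\omega$ is a finitely supported $n$-cocycle on $\mathcal C$. Its value on $[\bar M]$ is $\deg f$, and it vanishes on boundaries of infinite chains.
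\end{proof}

\begin{theorem}\label{T:not area}
No manifold $M$ of type $2$ is area enlargeable.
\end{theorem}

\begin{proof}
Let $Y=Y_{2,n}$ and triangulate $M$. A classifying space for $\pi_1(M)$ can be built by attaching cells of dimension at least $3$ to $M$. Since $Y$ and $M\times[0,1]$ are compact, there are a finite subcomplex $W\supset M$ of it and a map $\psi:Y\to W$ such that $\psi\circ\varphi$ is homotopic to the inclusion of $M$.

Write $T=\rmT^2\times S$, where $\rmT^2$ is the product of the fibre circles of the two factors $T_y$, and $S$ is an $(n-2)$-torus. Give $\rmT^2$ its standard cell structure, triangulate $S$, and choose a cellular map $g:T\to W$ homotopic to $\psi\circ\sigma$.

Let $\Lambda\le\pi_1(M)$, and denote the corresponding coverings and lifted maps by bars. By \eqref{E:transfer},
\begin{equation}\label{E:W}
[\bar M]=\bar\psi_*\bar\sigma_*[\bar T]=\bar g_*[\bar T]\quad\text{in }H_n^{\lf}(\bar W;\RR).
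\end{equation}
We shall find a complex $\mathcal C$ as in Lemma~\ref{L:chains} in which $[\bar M]$ vanishes, with $A$ independent of $\Lambda$. This proves the theorem. If $\bar\sigma_*[\bar T]=0$, we can take $\mathcal C=C_*(\bar W)$.

Otherwise $\zeta_1^m,\zeta_2^m\in\Lambda$, by Proposition~\ref{P:close}. The translation action of $\RR^2$ on the factor $\rmT^2$ lifts to $\bar T$. Its orbits are tori which cover $\rmT^2$ with degree at most $m^2$, and the orbit space $\bar S$ is a covering of $S$. For a $j$-simplex $s$ of $\bar S$, let $P(s)$ be the fundamental chain of its preimage in $\bar T$. This is a sum of at most $m^2$ cells of dimension $j+2$. Since the orbits are closed surfaces, $\partial P(s)=P(\partial s)$. Also $P[\bar S]=[\bar T]$.

Let $\mathcal C$ be the mapping cone of $\bar g_\#\circ P$, that is,
\[
\mathcal C_j=C_j(\bar W)\oplus C_{j-3}(\bar S),\qquad\partial(x,s)=\big(\partial x+\bar g_\#P(s),\,-\partial s\big).
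\]
This is a based complex, and all its basis elements outside $C_*(\bar M)$ have degree at least $3$. It is $A$-bounded for a constant $A$ that depends only on $W$, $S$, $g$ and $m$. Finally,
\[
\partial\big(0,[\bar S]\big)=\big(\bar g_\#[\bar T],0\big),
\]
so $[\bar M]=0$ in $H_n^{\lf}(\mathcal C;\RR)$ by \eqref{E:W}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{IntroT:B}]
By Lemma~\ref{L:exist} there is a spin $n$-manifold of type $2$. It has infinite K-cowaist by Proposition~\ref{P:Kcw}, and it is not area enlargeable by Theorem~\ref{T:not area}. Any two spin manifolds of type $1$ are finitely area enlargeable by Theorem~\ref{T:area}, while their product is of type $2$.
\end{proof}

\begin{remark}\label{R:questions}
Two questions are left open. The group $\Gamma$ is not residually finite, by Lemma~\ref{L:Deligne}, and we do not know whether examples as in Theorem~\ref{IntroT:A} exist with residually finite fundamental group. Also, the method says nothing about aspherical manifolds. It relies on the vanishing of the lifted fundamental class in the locally finite homology of most coverings of $Y_{k,n}$, including the universal one.
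\end{remark}

\end{document}
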